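# Cubic lower bounds for shortest paths and connectivity in tropical and monotone circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every (min,+) circuit computing the shortest s–t path length in $K_n$ has $\Omega(n^3)$ gates. Thus Bellman–Ford is optimal among pure dynamic programs. We also prove that monotone Boolean circuits for s–t connectivity and for graph connectivity need $n^3/\mathrm{polylog}\,n$ gates. To our knowledge, only the trivial bound $\Omega(n^2)$ was known for each of these problems.

## 1. Introduction

A *(min,+) circuit* has variables and nonnegative constants as inputs, and fan-in-two gates min and +. It is the standard model of pure dynamic programming. A *monotone circuit* has fan-in-two AND and OR gates. Size is the number of gates. Our variables $x_e$ are indexed by the edges of $K_n$.

Bellman–Ford gives a (min,+) circuit of size $O(n^3)$ for the s–t distance. It also gives monotone circuits of that size for s–t connectivity and for connectivity. Are these circuits optimal? See Jukna [8] for this problem in both models. Grochow [6, §5] asks whether directed s–t connectivity requires monotone size $\Omega(n^3)$.

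### Previous results

The known bounds need many outputs, restrict the model, or measure another resource.

- **Many outputs.** All-pairs distances and Boolean matrix products need $\Omega(n^3)$ gates in the respective models (Kerr [12]; Pratt, Paterson, Mehlhorn–Galil, see [14]).
- **Restricted additions.** Jukna and Schnitger [9] proved a form of Bellman–Ford optimal among tropical switching networks, where one operand of each addition is an input.
- **Relaxation algorithms.** Eppstein [4] proved an $\Omega(n^3)$ bound for non-adaptive sequences of edge relaxations. Hu and Kozma [7] found the optimal constant, and Atalig et al. [2] allowed some adaptivity.
- **Depth.** Karchmer–Wigderson [11] and Goldmann–Håstad [5] proved monotone depth bounds for the two connectivity problems. These do not give superquadratic circuit size.

The recent lower bounds of Kluk and Nederlof [13] for tropical circuits concern tours and spanning trees, not shortest paths.

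### New results

Let $d(x)$ be the s–t distance under nonnegative weights $x$. Let $d_h(x)$ be the least weight of an s–t path with at most $h$ edges. Throughout, $3\le h\le n-1$, $n$ is large, and logarithms are binary.

**Theorem 1.** Every (min,+) circuit $\Phi$ with $d(x)\le\Phi(x)\le d_h(x)$ for all $x\ge0$ has size $\Omega(hn^2)$.

With the Bellman–Ford upper bound, the (min,+) complexity of $d_h$ is therefore $\Theta(hn^2)$, and that of $d=d_{n-1}$ is $\Theta(n^3)$.

**Theorem 2.** Suppose a monotone circuit accepts every s–t path with at most $h$ edges and rejects every graph with no s–t path. Then its size is
$$\Omega\big(hn^2/(\log n\log\log n)^3\big).$$
In particular, s–t connectivity needs monotone size $n^3/\log^{3+o(1)}n$.

For a colouring $z\in\{0,1\}^n$ of the vertices, let $G_z$ be the graph of all monochromatic edges.

**Theorem 3.** Suppose a monotone circuit accepts at least half of all Hamiltonian paths and rejects $G_z$ for at least a quarter of all $z$. Then its size is $\Omega(n^3/\log^{24}n)$. In particular, this bound holds for graph connectivity.

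The directed versions follow by identifying $x_{uv}$ with $x_{vu}$. Theorem 1 settles the tropical question. Theorems 2 and 3 settle the Boolean questions up to polylogarithmic factors, which we do not remove.

Jukna and Seiwert [10, Theorem 4.3] show that a (min,+) circuit approximating a minimization problem within any finite factor yields a monotone circuit, no larger, for its Boolean version. This gives the following.

**Corollary 4.** Approximating the s–t distance, or the minimum spanning tree weight, within any finite factor requires (min,+) circuits of size $n^3/\mathrm{polylog}\,n$.

### Method

We start from the key idea of Jukna and Seiwert [10]. Every gate carries a rectangle, formed by the vectors it produces and their valid completions. The rectangle is independent of the input, while the way a solution is traced through the rectangles may depend on that solution.

They charge each solution to one rectangle. We charge a path to linearly many rectangles and use their order in the circuit. Some use of the order is necessary, since with feedback loops $O(n^2)$ gates would suffice.

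Section 2 shows that a fixed schedule of local operations needs cubic cost to assemble a random path. The remaining sections turn circuits into such schedules. For Boolean circuits this uses Razborov's approximation method [16], with robust sunflowers as in Rossman [17], and the paths and cuts of [11].

Nodes of a circuit are numbered in topological order. The inputs of gate $g$ are $g'$ and $g''$, and $S$ denotes the circuit size.

## 2. Assembling a path

View an ordering $u_1,\dots,u_\ell$ of a set $U$ as the inner vertices of a path with edges $e_0,\dots,e_\ell$, where $u_k$ lies between $e_{k-1}$ and $e_k$. For a set $Z$ of these edges, put
$$\partial Z=\{u_k:\text{exactly one of }e_{k-1},e_k\text{ lies in }Z\}.$$

A *schedule* on $U$ is a finite set $\mathcal J$ of pairs $(g,J)$, where $g$ is an integer *time* and $J\subseteq U$. Its *cost* is
$$\sum_{(g,J)\in\mathcal J}|J|^2(|J|-1).$$
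Each summand counts the triples $(a,b,c)\in J^3$ with $b\ne c$.

Given an ordering, a *step* is a triple $(g,Z',Z'')$ with $\partial Z'\cup\partial Z''\subseteq J$ for some $(g,J)\in\mathcal J$. Its *result* is $Z'\cup Z''$. The schedule *assembles* the ordering if there is a set of steps such that:

1. in every step, each of $Z'$ and $Z''$ has at most one edge or is contained in the result of a step with strictly smaller time;
2. some step has result $\{e_0,\dots,e_\ell\}$.

**Lemma 5.** If $|U|=\ell\ge4$, a schedule of cost $M\le\ell^3/700$ assembles at most a $2^{-\lfloor\ell/4\rfloor}$ fraction of the orderings of $U$.

*Proof.* Fix an assembled ordering and its steps. For $1\le k\le\ell$, choose a step $(\tau_k,Z',Z'')$ of least time whose result contains both $e_{k-1}$ and $e_k$. By condition 1 and minimality, neither $Z'$ nor $Z''$ contains both edges. Say $e_{k-1}\in Z'\setminus Z''$ and $e_k\in Z''\setminus Z'$.

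Let $i_k$ be least and $j_k$ greatest such that
$$e_{i_k},\dots,e_{k-1}\in Z',\qquad e_k,\dots,e_{j_k-1}\in Z''.$$
Write $u_0=u_{\ell+1}=\bot$. The definition of a step and condition 1 give, respectively:

- **(a)** $u_{i_k},u_k,u_{j_k}\in J\cup\{\bot\}$ for some $(\tau_k,J)\in\mathcal J$;
- **(b)** $\tau_r<\tau_k$ whenever $i_k<r<j_k$ and $r\ne k$.

Let $m=\lfloor\ell/4\rfloor$, and consider the $2m$ position pairs $(1,2),(3,4),\dots,(4m-1,4m)$. Either $m$ of these pairs $(k,k+1)$ have $\tau_k\le\tau_{k+1}$, or $m$ have $\tau_k\ge\tau_{k+1}$. The two cases are symmetric under reversing the path, so consider the first. Let $I$ be the set of first positions of $m$ such pairs.

For $k\in I$, property (b) forces $j_k=k+1$. Define the *record*
$$R_k=(\tau_k,u_{i_k},u_k,u_{k+1}).$$
By (a), it has the form $(g,a,b,c)$, where $(g,J)\in\mathcal J$, the vertices $b,c\in J$ are distinct, and $a\in(J\setminus\{b\})\cup\{\bot\}$. So at most $M$ records are possible.

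Encode the ordering by the case, the set $I$, the **unordered** set $\{R_k:k\in I\}$, and the relative order of the $\ell-2m$ vertices outside the chosen pairs.

We decode from left to right. At a position outside the chosen pairs, take the next vertex from the given order. At a position $k\in I$, we know $u_1,\dots,u_{k-1}$ and have used the records of all earlier pairs. Call an unused record *ready* if its second entry is $\bot$ or one of $u_1,\dots,u_{k-1}$.

The record $R_k$ is ready. If $R_{k'}$ is ready and $k'>k$, then $i_{k'}<k<k'$, so $\tau_k<\tau_{k'}$ by (b). Hence $R_k$ is the unique ready record of least time. It reveals $u_k$ and $u_{k+1}$.

There are at most $2\binom{2m}{m}\le4^m$ choices for the case and $I$. Since $m\ge\ell/8$, the assembled fraction is at most
$$4^m\binom Mm\frac{(\ell-2m)!}{\ell!}\le\Big(4\cdot\frac{eM}{m}\cdot\frac4{\ell^2}\Big)^m\le\Big(\frac{128eM}{\ell^3}\Big)^m\le2^{-m}.\qquad\square$$

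A *$p$-random* subset contains each element independently with probability $p$.

**Corollary 6.** Let $U$ be a $p$-random subset of an $N$-element set, with $\mu=pN\ge8$. Let $\mathcal J(U)$ be a schedule on $U$. Suppose the following implication holds with probability at least $3/4$: if $4\le|U|\le2\mu$, then $\mathcal J(U)$ assembles every ordering of $U$. Then the expected cost of $\mathcal J(U)$ is $\Omega(\mu^3)$.

*Proof.* By Chebyshev's inequality, $\mu/2\le|U|\le2\mu$ with probability at least $1/2$. By Lemma 5, the cost therefore exceeds $(\mu/2)^3/700$ with probability at least $1/4$. $\square$

## 3. Proof of Theorem 1

In this section and Section 5, $V$ is the set of the $N=n-2$ vertices other than $s,t$, and all colourings have $z_s=1$ and $z_t=0$. A *term* is a partial 0/1 assignment to $V$. Its size is the size of its domain.

Consider a path $P=s,u_1,\dots,u_\ell,t$ with edges $e_0,\dots,e_\ell$. For $0\le k\le\ell$, let $\rho_k$ be the term setting $u_1,\dots,u_k$ to 1 and $u_{k+1},\dots,u_\ell$ to 0. Under every colouring extending $\rho_k$, the only bichromatic edge of $P$ is $e_k$.

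### 3.1 Two lemmas on terms

A sequence $T=(T_u)_{u\in V}$ of subsets of $\{0,1\}$ *allows* a term $\alpha$ if $\alpha(u)\in T_u$ throughout the domain of $\alpha$.

**Lemma 7.** Let $T$ and $T'$ be random such sequences, each with independent coordinates. Suppose
$$\Pr[T_u\cap C\ne\emptyset]\le\Pr[T'_u\cap C\ne\emptyset]$$
for all $u$ and all $C\subseteq\{0,1\}$. Then, for any family of terms, $T'$ is at least as likely as $T$ to allow a member.

*Proof.* Replace one coordinate at a time. With the other coordinates fixed, the event is either certain or has the form $T_u\cap C\ne\emptyset$. $\square$

For $f:\{0,1\}^V\to\{0,1\}$ and $U\subseteq V$, let $D(f,U)$ be the set of $u\in U$ for which some term with domain inside $U\setminus\{u\}$ restricts $f$ to the function $z_u$ or $1-z_u$. This set grows with $U$.

**Lemma 8.** If $U$ is $1/3$-random, then $\mathbb E|D(f,U)|\le1$ for every $f$.

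*Proof.* Let $\mathcal A_u$ be the family of terms that leave $u$ unset and restrict $f$ to $z_u$ or $1-z_u$. Let $R$ be a random term in which each variable is independently 0, 1 or unset, with equal probabilities.

Apply Lemma 7 with $T_v=\{0,1\}$ for $v\in U$ and $T_v=\emptyset$ otherwise, and with $T'_v$ uniform on $\{0\},\{1\},\emptyset$. It gives
$$\begin{aligned}\Pr[u\in D(f,U)]&=\tfrac13\Pr[U\text{ contains the domain of a member of }\mathcal A_u]\\&\le\Pr[R\text{ leaves }u\text{ unset and extends a member of }\mathcal A_u].\end{aligned}$$
On the last event, $f|_R$ is $z_u$ or $1-z_u$. These events are therefore disjoint for different $u$. Sum over $u$. $\square$

### 3.2 Rectangles

We use the produced sets and residues of [10]. Each node $v$ of $\Phi$ produces a set $X_v$ of nonnegative integer vectors indexed by edges. A variable produces its unit vector, and a constant produces $0$. A min gate takes the union of the sets at its inputs, and a + gate takes their Minkowski sum. Then
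$$\Phi(x)=\min_{b\in X_{\rm out}}\big(\langle b,x\rangle+c_b\big)$$
for some constants $c_b\ge0$. Identify edge sets with their characteristic vectors. We need two facts.

**(F1)** *The support of every $b\in X_{\rm out}$ contains an s–t path.* Otherwise, weights 0 on that support and $c_b+1$ elsewhere give $\Phi<d$.

**(F2)** *Every s–t path $P$ with at most $h$ edges lies in $X_{\rm out}$.* Put weight 1 on $P$ and $h+1$ elsewhere. Some $b\in X_{\rm out}$ has $\langle b,x\rangle\le|P|$. Its support lies in $P$, so it equals $P$ by (F1). The weight bound then forces $b=P$.

The *residue* of $v$ is the set $Y_v$ of nonnegative integer vectors $y$ with $X_v+y\subseteq X_{\rm out}$. Call $Z\subseteq P$ a *piece of $P$ at $v$* if $Z\in X_v$ and $P\setminus Z\in Y_v$. As in the decomposition lemma of [10]:

- A path $P$ as in (F2) is a piece at the output.
- A piece at a min gate $g$ is a piece at one of its inputs, because $Y_g\subseteq Y_{g'}\cap Y_{g''}$.
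- A piece $Z$ at a + gate $g$ is a disjoint union of pieces at $g'$ and $g''$. Indeed, write $Z=Z'+Z''$ with $Z'\in X_{g'}$ and $Z''\in X_{g''}$. Then $X_{g'}+Z''+(P\setminus Z)\subseteq X_{\rm out}$, and symmetrically for $g''$.

Define $f_v(z)=1$ if and only if some vector in $X_v$ has its support inside $G_z$. This function does not depend on any path.

**Lemma 9.** If $P$ has inner vertex set $U$ and $Z$ is a piece of $P$ at $v$, then $\partial Z\subseteq D(f_v,U)$.

*Proof.* Let $z$ extend $\rho_k$. If $e_k\notin Z$, then $Z\subseteq G_z$, so $f_v(z)=1$.

If $e_k\in Z$, then $P\setminus Z\subseteq G_z$. For each $a\in X_v$, the support of $a+(P\setminus Z)$ contains an s–t path by (F1), and hence a bichromatic edge. That edge must come from $a$. Thus $f_v(z)=0$.

Now let $u_k\in\partial Z$. Then $\rho_{k-1}$ and $\rho_k$ restrict $f_v$ to opposite constants. They differ only at $u_k$, so their common part restricts $f_v$ to $z_{u_k}$ or $1-z_{u_k}$. $\square$

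### 3.3 Counting

Set $p=(h-1)/(27N)\le1/27$ and $\mu=pN$.

The paths $s,u,v,t$ show that $\Phi$ depends on every $x_{uv}$ with $u,v\in V$. So $S=\Omega(n^2)$, which proves the theorem when $\mu<8$. Assume $\mu\ge8$.

Let $\mathcal J(U)$ consist of the pairs $(g,J_g(U))$ over all + gates $g$, where
$$J_g(U)=D(f_{g'},U)\cup D(f_{g''},U).$$

Suppose $4\le|U|\le2\mu$. Any ordering of $U$ gives an s–t path $P$ with at most $h$ edges. Take all triples $(g,Z',Z'')$ where $g$ is a + gate and $Z',Z''$ are pieces of $P$ at $g',g''$. They are steps by Lemma 9.

A piece at $v$ with at least two edges can be followed down through min gates to a + gate. It is therefore the result of a step of time at most $v$. This also applies to $P$ at the output. Hence $\mathcal J(U)$ assembles every ordering of $U$.

To bound the expected cost, write a $p$-random set as $U=U_1\cap U_2\cap U_3\cap U_4$, with independent sets of densities $1/3,1/3,1/3,27p$. Put $J^*=J_g(U_1\cap U_2\cap U_3)$. Monotonicity, independence and Lemma 8 give
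$$\mathbb E|J^*|^3\le\prod_{i=1}^3\mathbb E|J_g(U_i)|\le8.$$
Also $J_g(U)\subseteq J^*\cap U_4$. A triple with $b\ne c$ lies in $U_4$ with probability at most $(27p)^2$. So the expected cost is at most $8(27p)^2S$.

Corollary 6 now gives $p^2S=\Omega(p^3N^3)$. Thus $S=\Omega(hn^2)$. $\square$

## 4. Approximating monotone circuits

We use the spread lemma of Alweiss, Lovett, Wu and Zhang [1], as sharpened by Rao [15] and Tao. The form below follows from [3, Theorem 3]; the case $r=1$ is immediate.

**Spread lemma.** There is an absolute constant $K\ge1$ with the following property. Let $r\ge1$, $0<\varepsilon\le1/2$ and $\kappa\ge K\log(r/\varepsilon)$. Let $\mathcal F$ be a family of at least $\kappa^r$ sets of size $r$, with each nonempty set $T$ contained in at most $\kappa^{r-|T|}$ members. Then a $1/2$-random subset of the ground set contains a member of $\mathcal F$ with probability at least $1-\varepsilon$.

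We approximate gates by disjunctions of *conditions* on a uniformly random colouring $z$. Sections 5 and 6 use different kinds of conditions. Each will specify a size $|\alpha|$ for conditions, a notion of *sparse* family, and parameters $L\ge2$, $w\ge2$ and $\varepsilon$, with these properties.

- **(C1)** A satisfiable conjunction $\alpha\wedge\beta$ is a condition of size at most $|\alpha|+|\beta|$.
- **(C2)** A sparse family has at most $L^k$ members of size $k$, and its subfamilies are sparse.
- **(C3)** For each edge $e$, the statement $e\in G_z$ is the disjunction of a given sparse family of conditions of size at most 2.
- **(C4)** Every non-sparse family of conditions of size at most $2w$ has a *core*. This is a condition $\beta$ of size at most $2w$, implied by at least two members, with $\Pr[\beta\text{ holds and no member holds}]\le\varepsilon$.

**Lemma 10.** Assume (C1)–(C4). The nodes $v$ of a monotone circuit have sparse families $\mathcal D_v^+$, whose members of size at most $w$ form $\mathcal D_v$, such that:

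- **(A1)** At an input, both families are the one given in (C3).
- **(A2)** At an OR gate $g$, each member of $\mathcal D_{g'}\cup\mathcal D_{g''}$ implies a member of $\mathcal D_g^+$. At an AND gate, the same holds for each satisfiable $\alpha\wedge\beta$ with $\alpha\in\mathcal D_{g'}$ and $\beta\in\mathcal D_{g''}$.
- **(A3)** The probability that $z$ satisfies a member of $\mathcal D_{\rm out}$ while the circuit rejects $G_z$ is at most $4SL^{2w}\varepsilon$.

*Proof.* At a gate $g$, start with the conditions listed in (A2). Each $\mathcal D_v$ has at most $2L^w$ members, so there are at most $4L^{2w}$ such conditions.

While the family is not sparse, take a core $\beta$, delete all members implying it, and insert $\beta$. Each round shrinks the family and enlarges its set of satisfying colourings by measure at most $\varepsilon$. Let $\mathcal D_g^+$ be the final family.

The colourings added in all rounds at all gates have measure at most $4SL^{2w}\varepsilon$. For any other $z$, induction on $v$ shows that if $z$ satisfies a member of $\mathcal D_v$, then $v$ accepts $G_z$. $\square$

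Members of $\mathcal D_v^+\setminus\mathcal D_v$ are called *discarded*.

## 5. Proof of Theorem 2

We may assume $S\le n^3$. Put
$$w=\lceil4\log n\rceil,\qquad\varepsilon=w^{-5w},\qquad L=K\log(2w/\varepsilon)=\Theta(\log n\log\log n).$$

**Conditions.** The conditions are terms. A family is *sparse* if, for every term $\beta$ and every $r\ge0$, at most $L^r$ members of size $|\beta|+r$ extend $\beta$. Properties (C1) and (C2) are clear. For (C3), use the at most two assignments to the endpoints of $e$ in $V$ that make $e$ monochromatic.

For (C4), choose a violating pair $(\beta,r)$ with $r$ least. Then $r\ge1$. View terms as sets of literals, and remove $\beta$ from the more than $L^r$ offending members. By minimality of $r$, the resulting family satisfies the hypothesis of the spread lemma with $\kappa=L$. So a $1/2$-random set of literals contains a member with probability at least $1-\varepsilon$.

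By Lemma 7, a uniform colouring satisfies a member with at least that probability: for $|C|=0,1,2$, the probabilities to compare are $0,\frac12,\frac34$ and $0,\frac12,1$. Hence $\beta$ is a core.

Apply Lemma 10. For large $n$ we have $L\le w^2$, so $4SL^{2w}\varepsilon\le4(2/w)^w<2^{-w}$. The circuit rejects every $G_z$, and a term of size at most $w$ holds with probability at least $2^{-w}$. Thus (A3) gives $\mathcal D_{\rm out}=\emptyset$.

**The schedule.** Put $p=(h-1)/(18LN)$ and $\mu=pN$. If $\mu<8$, the bound $S=\Omega(n^2)$ from the paths $s,u,v,t$ suffices. Assume $\mu\ge8$, and let $U$ be $p$-random.

Call a term *local* if its domain lies in $U$. The probability that some discarded term is local is at most
$$S\sum_{k>w}(Lp)^k\le n^3\,18^{-w}=o(1).$$
For an AND gate $g$, let $J_g$ be the union of the domains of the local members of $\mathcal D_{g'}\cup\mathcal D_{g''}$. The pairs $(g,J_g)$ form $\mathcal J(U)$.

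Suppose no discarded term is local and $4\le|U|\le2\mu$. Take any ordering of $U$. Its path $P$ is accepted by the circuit. Define
$$Z_v=\{e_k:\rho_k\text{ extends no member of }\mathcal D_v\}.$$
At an input $x_e$ with $e\in P$, this set is $\{e\}$. At the output it is all of $P$. Since no local term is discarded, (A2) gives
$$Z_g\subseteq Z_{g'}\cap Z_{g''}\ \text{ at OR gates},\qquad Z_g\subseteq Z_{g'}\cup Z_{g''}\ \text{ at AND gates}.$$

The terms $\rho_{k-1}$ and $\rho_k$ differ only at $u_k$, and they extend only local terms. So every vertex of $\partial Z_v$ lies in the domain of a local member of $\mathcal D_v$.

Take the steps $(g,Z_{g'},Z_{g''})$ over all AND gates accepting $P$. By induction, for every node $v$ accepting $P$, the set $Z_v$ has at most one edge or lies in the result of a step of time at most $v$. Hence the ordering is assembled.

**The cost.** Every triple $(a,b,c)\in J_g^3$ with $b\ne c$ is covered by three local terms whose domains have a union of some size $r\ge2$. Those three terms cover at most $r^3$ triples.

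At most $8(r+1)^2\,9^rL^r$ triples of terms from $\mathcal D_{g'}\cup\mathcal D_{g''}$ have a union of domains of size $r$. To see this, choose:

- which of the two families each term comes from;
- the numbers $r_1+r_2+r_3=r$ of new variables that the terms introduce;
- for each term in turn, its restriction to the earlier variables, and then its extension.

The second and third terms each have at most $3^r$ possible restrictions. By sparsity, the $i$th term then has at most $L^{r_i}$ extensions.

Each such triple of terms is local with probability $p^r$. Since $9Lp\le1/2$, the expected cost is at most
$$S\sum_{r\ge2}8(r+1)^2r^3(9Lp)^r=O(SL^2p^2).$$
Corollary 6 gives $S=\Omega(pN^3/L^2)=\Omega(hn^2/L^3)$. $\square$

## 6. Proof of Theorem 3

A Hamiltonian path uses every vertex, so we need a different notion of locality. Colourings are now uniform on $\{0,1\}^n$. Assume $S\le n^3$, and put
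$$L=\log^2n,\qquad w=\lceil2\log n/\log\log n\rceil,\qquad\varepsilon=n^{-14}.$$
Then $n^4\le L^w\le n^5$.

### 6.1 Patterns

A *pattern* $\alpha$ is a partition of the vertices, read as the condition that each class is monochromatic. Its support $V(\alpha)$ is the union of its non-singleton classes, and $|\alpha|=|V(\alpha)|$. Conjunction is the join of partitions, and $\alpha$ implies $\beta$ exactly when $\beta$ refines $\alpha$.

A family is *sparse* if it has at most $L^k$ members of size $k$, for every $k$. Properties (C1) and (C2) are clear. For (C3), use the pattern whose only non-singleton class is $e$.

For (C4), suppose there are more than $L^k$ members of size $k$. Then $2\le k\le2w$. In each of them, give the non-singleton classes distinct labels from $[k]$. A random map $\lambda:[n]\to[k]$ agrees with a given labelling on its support with probability $k^{-k}$. So some $\lambda$ agrees with more than $\kappa^k$ members, where $\kappa=L/k$. These members have distinct supports. For large $n$, we have $\kappa\ge K\log(k/\varepsilon)$.

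Choose a maximal set $T$ contained in more than $\kappa^{k-|T|}$ of these supports. Then $|T|<k$. After deleting $T$, the supports containing it satisfy the hypothesis of the spread lemma. Let $\beta$ be the pattern whose classes are the fibres of $\lambda$ on $T$, with singletons elsewhere. Every member corresponding to one of these supports implies $\beta$, and there are at least two such members.

Fix a colouring of $T$ satisfying $\beta$, and choose $c:[k]\to\{0,1\}$ with $z_u=c(\lambda(u))$ on $T$. The set
$$W=\{u\notin T:z_u=c(\lambda(u))\}$$
is $1/2$-random. With probability at least $1-\varepsilon$, one of the supports lies in $T\cup W$, and its pattern is then satisfied. So $\beta$ is a core.

Apply Lemma 10. The error in (A3) is at most $4/n<1/4$. Hence $\mathcal D_{\rm out}$ does not contain the pattern of size 0.

### 6.2 Local patterns

Put $\ell=\lfloor n/(192L^4)\rfloor$. Split the positions $1,\dots,n$ into consecutive blocks with sizes between $\ell$ and $2\ell$. A uniformly random ordering of the vertices gives a Hamiltonian path $P$. Let $\mathbf U=(U_1,\dots,U_q)$ list the vertex sets of its blocks.

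Two vertices are *near* if they lie in the same block or in consecutive blocks. A pattern is *local* if any two vertices in the same class are near. This depends only on $\mathbf U$.

Fix a pattern of size $k\le2w$. Reveal the position of one vertex in each non-singleton class, and then reveal the rest of the support. The rest has at least $k/2$ vertices. Each is near its class representative with conditional probability at most $6\ell/(n-2w)\le(2L)^{-4}$. Therefore
$$\Pr[\alpha\text{ is local}]\le(2L)^{-2|\alpha|}.\tag{1}$$
Two fixed patterns are thus both local with probability at most $(2L)^{-|\alpha|-|\beta|}$.

Define
$$M(\mathbf U)=\sum_{g\text{ AND}}\ \sum_{\substack{\alpha\in\mathcal D_{g'},\ \beta\in\mathcal D_{g''}\\\text{both local}}}(|\alpha|+|\beta|)^3.$$
By sparsity,
$$\mathbb E M\le S\sum_{k,k'\ge0}(k+k')^3\,2^{-k-k'}=176S.$$

Call $\mathbf U$ *good* if:

- **(G1)** no discarded pattern is local;
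- **(G2)** no member of $\mathcal D_{\rm out}$ is local;
- **(G3)** $M(\mathbf U)\le1760S$.

By (1), the first two fail with probability at most $S\sum_{k>w}(4L)^{-k}\le1/n$ and $\sum_{k\ge2}(4L)^{-k}=o(1)$, respectively. By Markov's inequality, (G3) fails with probability at most $1/10$.

For each block $U_a$, let the schedule $\mathcal J_a$ consist of the pairs
$$\big(g,\ (V(\alpha)\cup V(\beta))\cap U_a\big)$$
over the triples $(g,\alpha,\beta)$ in the sum defining $M$. It depends only on $\mathbf U$, and its cost is at most $M(\mathbf U)$.

### 6.3 Some block is assembled

**Lemma 11.** If $\mathbf U$ is good and the circuit accepts $P$, then for some $a$ the schedule $\mathcal J_a$ assembles the ordering of $U_a$ along $P$.

*Proof.* Process the nodes accepting $P$ in topological order. We try to give each a local *witness* $\alpha_v\in\mathcal D_v$. An input $x_e$ with $e\in P$ gets the pattern of $e$, which is local.

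At an OR gate $g$, let $\gamma_g$ be the witness of an accepting input. At an AND gate, let $\gamma_g=\alpha_{g'}\wedge\alpha_{g''}$. If $\gamma_g$ is not local, stop. Otherwise (A2) gives a refinement $\alpha_g\in\mathcal D_g^+$ of $\gamma_g$. It is local, so it lies in $\mathcal D_g$ by (G1).

By (G2), the process stops at some gate $g^*$, necessarily an AND gate. A class of $\gamma_{g^*}$ contains two vertices that are not near. Some whole block $U_a$ lies strictly between them on $P$. Let $Q$ be the subpath of $P$ whose inner vertex set is $U_a$.

For an edge $e$ of $Q$, let $z^e$ colour the vertices before $e$ on $P$ with 1 and the others with 0. For a pattern $\alpha$, put
$$Z(\alpha)=\{e\in Q:z^e\text{ violates }\alpha\}.$$
These sets have the following properties:

- $Z(\alpha\wedge\beta)=Z(\alpha)\cup Z(\beta)$.
- If $\alpha$ implies $\beta$, then $Z(\beta)\subseteq Z(\alpha)$.
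- $\partial Z(\alpha)\subseteq V(\alpha)\cap U_a$, because the colourings for adjacent edges differ only at their common vertex.
- An input witness has $|Z(\alpha)|\le1$, while $Z(\gamma_{g^*})$ is all of $Q$.

Take the steps $(g,Z(\alpha_{g'}),Z(\alpha_{g''}))$ over the processed AND gates, including $g^*$. By induction, each $Z(\alpha_v)$ has at most one edge or lies in the result of a step of time at most $v$. The step at $g^*$ has result $Q$. $\square$

Suppose now that $1760S\le\ell^3/700$. Given a good $\mathbf U$, the ordering of each block is uniform. By Lemma 5, each block is assembled with probability at most $2^{-\lfloor\ell/4\rfloor}$. Lemma 11 then gives
$$\Pr[\text{the circuit accepts }P]\le\tfrac1{10}+o(1)+n\,2^{-\lfloor\ell/4\rfloor}<\tfrac12,$$
a contradiction. Hence $S=\Omega(\ell^3)=\Omega(n^3/\log^{24}n)$. $\square$
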